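# Boundedness of hyperbolic components of disjoint type

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hyperbolic component in the moduli space of degree $d$ rational maps has disjoint type if its maps have $2d-2$ attracting cycles. We determine, in every degree, which of these components are bounded. A component is unbounded exactly when the periodic internal rays of its center form one of two explicit patterns. We also determine all limits of the multipliers along diverging sequences. This extends Epstein's classification from degree $2$ to all degrees and proves the description of the obstructed boundary conjectured by Dudko and Luo. The proof studies rescaling limits of almost invariant quadratic differentials.

## 1. Introduction

**Context.** Write $\mathbb S$ for the Riemann sphere, $\mathrm{Rat}_d$ for the space of rational maps of degree $d\ge2$, and $\mathrm{rat}_d$ for the space of their Möbius conjugacy classes. A hyperbolic component of $\mathrm{rat}_d$ is *bounded* if its closure is compact. By analogy with Thurston's theorems on Kleinian groups, boundedness is expected to be a topological property of the dynamics [Mc].

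Makienko [Ma] and Tan [T] found a topological cause of unboundedness: a family of maps diverges when one pinches invariant arcs that form a closed curve. The difficulty is to exclude other causes. One must control arbitrary diverging sequences, whose multipliers may approach the unit circle tangentially or at irrational angles. The rescaling limits of [E1], [K] and [A] describe such sequences well when there are two critical points. Here we settle the problem for components of disjoint type in all degrees.

**Multipliers and connections.** Put $N=2d-2$, and let $H$ be a hyperbolic component whose maps have $N$ attracting cycles, of periods $p_1,\dots,p_N$. The immediate basin of each cycle contains exactly one critical point, which is simple. Once the fixed points are marked, the multipliers identify the component with the polydisk $\mathbb D^N$ (see [M2], [DL]). So there is a holomorphic family $(f_\lambda)_{\lambda\in\mathbb D^N}$ with $H=\{[f_\lambda]\}$, in which the $k$-th cycle has multiplier $\lambda_k$. The map with $\lambda=0$ is the *center*.

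Following [DL], the *obstructed boundary* $\partial^\infty H\subset\overline{\mathbb D}^N$ is the closed set of limits of sequences $\lambda$ for which $[f_\lambda]$ diverges. It is empty if and only if $H$ is bounded. A point $\rho\in\overline{\mathbb D}^N$ is *rational* if each coordinate of modulus one is a root of unity.

Let $U$ be a periodic Fatou component of the center. Its return map is conjugate to $z^2$, so $U$ has internal rays, on whose angles this map acts by doubling. Let $\zeta$ be a root of unity of order $s$. Doubling has exactly one cycle that it permutes, in cyclic order, as $z\mapsto\zeta z$ permutes the $s$-th roots of unity [G]. The *$\zeta$-star* of $U$ is the union of the $s$ closed internal rays with these angles.

**Definition.** Let $\zeta\ne1$ be a root of unity.

- The pair $(k,\zeta)$ is a *simple connection* if, for a Fatou component of the $k$-th cycle, all rays of the $\zeta$-star land at one point. Its *face* is $\{\rho\in\overline{\mathbb D}^N:\rho_k=\zeta\}$.
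- The triple $(j,k,\zeta)$, with $j\ne k$ and $p_j=p_k$, is a *double connection* if the $\zeta$-star of a component of the $j$-th cycle and the $\bar\zeta$-star of a component of the $k$-th cycle have the same landing points. Its *face* is $\{\rho\in\overline{\mathbb D}^N:\rho_j=\zeta,\ \rho_k=\bar\zeta\}$.

**Objectives.** The closest earlier results are the following.

**Theorem A** (Epstein [E1]). *For $d=2$, the component $H$ is bounded if and only if neither attracting cycle is a fixed point.*

**Theorem B** (Dudko–Luo [DL]). *If the Julia sets of the maps in $H$ are Sierpiński carpets, then $H$ is bounded.*

Nie and Pilgrim [NP] extended Epstein's boundedness theorem to bicritical maps. Dudko and Luo conjectured that rational points are dense in $\partial^\infty H$ for every $H$ of disjoint type. They announced a sequel to [DL] that will prove this using a priori bounds for Siegel disks. Pilgrim had suggested (see the introduction of [E1]) that a component is bounded whenever the Fatou components are Jordan domains and no two of them share more than one periodic boundary point.

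Our goal is to compute $\partial^\infty H$ from the center alone. We use no renormalization bounds.

**Outline.** Section 2 collects facts on limits of rational maps and on pinching. A theorem of Cui and Tan [CT] handles the sequences whose multipliers either stay away from the circle or approach roots of unity within horodisks.

Section 3 treats the remaining multipliers. We show that such a multiplier can be pushed inward without stopping the divergence, unless its cycle is joined to another one by a *tube*. A tube is a cylinder on which an iterate is almost a translation. As in the Annuli Lemma of [A], the product of the multipliers at its two ends tends to $1$. A count of critical points shows that this product also controls the geometry of the tube. The tube therefore survives when the two multipliers are turned in opposite directions.

In Section 4 we combine these two moves to prove the main result.

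**Theorem 1** (Classification). *Let $H$ be a hyperbolic component of disjoint type, of any degree $d\ge2$. Then $\partial^\infty H$ is the closure of the union of the faces of the connections of its center.*

Rational points are dense in every face, so the density conjectured by Dudko and Luo follows. We also deduce the boundedness criterion.

**Theorem 2.** *The component $H$ is bounded if and only if its center has no connection. In particular, suppose that the periodic Fatou components are Jordan domains. Then $H$ is bounded in each of the following cases:*

1. *no two periodic Fatou components share more than one periodic boundary point;*
2. *the periods $p_1,\dots,p_N$ are pairwise distinct.*

Case 1 confirms Pilgrim's suggestion for disjoint type and contains Theorem B. Section 5 compares the results with explicit formulas in degree $2$.

## 2. Preliminaries

### 2.1. Some definitions and notation

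We work with sequences indexed by $n$ and omit the index. As in [Lu] and [FG], limits are taken along a fixed non-principal ultrafilter, and assertions are meant for all $n$ in some set of the ultrafilter. For positive sequences, $x\lesssim y$ means $\lim x/y<\infty$, $x\ll y$ means $\lim x/y=0$, and $x\asymp y$ means $x\lesssim y\lesssim x$.

We write $f=f_\lambda$. The sequence $\lambda$ *diverges* if $[f]$ has no limit in $\mathrm{rat}_d$. Otherwise $f$ converges in $\mathrm{Rat}_d$ after conjugation.

A sequence $G$ of rational maps of bounded degree converges, locally uniformly outside a finite set, to a rational map $g$, which may be constant. If $g$ is not constant, a *hole* is a point having no neighborhood on which the convergence is uniform.

**Lemma 2.1** (Holes). *Suppose that $g$ is not constant and has local degree $e$ at $x$. Then $x$ is a limit of solutions of $G=g(x)$. At least $e-1$ critical points $c$ of $G$, counted with multiplicity, satisfy $c\to x$ and $G(c)\to g(x)$. If $x$ is a hole, there are at least $e+1$ of them.*

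**Proof.** Let $D'$ be a small disk around $g(x)$. There is a small Jordan neighborhood $D$ of $x$, depending on $n$, such that $G:\partial D\to\partial D'$ has degree $e$. Let $W\subset D$ be the component of $G^{-1}(D')$ adjacent to $\partial D$. It maps onto $D'$ and contains $\deg(G|_W)-\chi(W)$ critical points. This number is $e-1$ if $W=D$, and at least $e+1$ otherwise. If $W=D$, then $x$ is not a hole, by Montel's theorem. ∎

A *scale* is a pair of sequences $(x,r)$ with $x\in\mathbb C$ and $r>0$. It has the coordinate $u=(z-x)/r$. The limit of a map or a differential *at this scale* is the limit of its expression in $u$. For a dynamical map $F$, this is the limit of $(F(x+ru)-x)/r$.

For a nonzero rational function $E=\alpha\prod(z-z_i)^{n_i}$ of bounded degree, put
$$|E|_{x,r}=|\alpha|\prod\max(r,|x-z_i|)^{n_i}.$$
Examining each factor shows that $E(x+ru)/|E|_{x,r}$ tends to a nonzero rational function. Its order of growth at infinity is the sum of the $n_i$ with $|x-z_i|\lesssim r$.

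**Lemma 2.2** (First scale). *Let $F$ have bounded degree at least $2$ and fix $\infty$ with multiplier $\mu\to\mu_\infty\in\mathbb C^*$. For every sequence $x\in\mathbb C$, one of the following holds.*

1. *The limit of $F$ at every scale $(x,r)$ is $u/\mu_\infty$. We then put $r(x)=0$.*
2. *There is $r(x)>0$ such that the limit is $u/\mu_\infty$ for $r\gg r(x)$, while the limit $g_x$ at $(x,r(x))$ is a different map, with $g_x(u)=u/\mu_\infty+O(1)$ near infinity.*

*The second case holds if $x$ is a critical point or a pole.*

**Proof.** Put $E(z)=F(z)-x-(z-x)/\mu$ and $\psi(r)=|E|_{x,r}/r$. The limit at $(x,r)$ is $u/\mu_\infty$ exactly when $\psi(r)\to0$. For each $n$, the function $\psi$ is continuous and tends to $0$ at infinity. It is piecewise monomial, with boundedly many pieces and bounded integer exponents.

Suppose that $\lim\psi(r)>0$ for some $r$. Choose $\varepsilon>0$ smaller than this limit and than all nonzero limits of $\psi$ at its break points. Let $r(x)$ be the largest solution of $\psi=\varepsilon$. At any break point $\ge r(x)$ we have $\psi\to0$, so such a point is $\gg r(x)$. The exponent to the right of $r(x)$ is therefore negative. This gives case 2.

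If $x$ is a pole, or a critical point (where $E'=-1/\mu$), then $\psi(r)\ge1/|\mu|$ for small $r$. ∎

We will also use the following consequence of Cauchy's formula. If $E$ is holomorphic outside finitely many disjoint disks $D_i\subset\mathbb C$, including at $\infty$, then
$$|E(z)-E(\infty)|\le\sum_i\operatorname{osc}_{\partial D_i}E\qquad\text{outside the doubled disks }2D_i.\tag{2.1}$$

### 2.2. Cylinders

The *cylinder* with ends $a\ne b$ is $\mathbb S\setminus\{a,b\}$. We choose a Möbius coordinate $z$ sending $a,b$ to $\infty,0$, put $w=\log z$, and use the flat metric $|dw|$. The ends are at infinite distance from all other points.

**Lemma 2.3.** *Let $G$ have bounded degree and fix $0$ and $\infty$, and let $\delta\to0$. Suppose that $G$ is injective outside boundedly many disks of radius $O(\delta)$ in the cylinder. Then these disks can be merged and enlarged into disks $D_i$ of radius $O(\delta)$, at mutual distances $\gg\delta$, with the following properties.*

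1. *A disk containing a critical point also contains a zero or a pole of $G$.*
2. *Outside the disks, $G(z)=G'(0)\,z\,e^{\omega(z)}$, where $\omega$ is holomorphic, $\omega(0)=0$ and $\omega=O(\delta)$.*
3. *The image of the complement of the disks covers $\mathbb S$, apart from boundedly many disks of radius $O(\delta)$.*
4. *The product of the multipliers at $0$ and $\infty$ is $e^{-\omega(\infty)}$, and*
$$\omega(\infty)=\sum_i\frac1{2\pi i}\int_{\partial D_i}\omega\,dw=O(\delta^2).$$

We call the $D_i$ the *exceptional disks* of $G$.

**Proof.** Merge the disks that are at distance $O(\delta)$, so that $G$ is injective near the closed complement $\Omega$. The Jordan curve $G(\partial D_i)$ has $G(\Omega)\ni0,\infty$ on one side. In the coordinate $w$ it is thus a positively oriented Jordan curve of the plane. Hence $\omega$ is single-valued. By the theorem of turning tangents, $1+d\omega/dw=zG'/G$ has winding number zero along $\partial D_i$.

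The rational function $zG'/G$ equals $1$ at $0$, has no zero or pole in $\Omega$, and has equally many zeros and poles in each $D_i$. This proves 1. It also shows that this function is a product of boundedly many factors $(1-z/\alpha)/(1-z/\beta)$, with $\alpha,\beta$ in the same disk. Each factor is bounded outside the doubled disks. So $\omega$ oscillates by $O(\delta)$ on circles of radius $O(\delta)$ around them, and (2.1) gives 2 after another enlargement.

The curves $G(\partial D_i)$ now have diameter $O(\delta)$, which gives 3. The residue theorem for $\omega\,dz/z$ gives 4. ∎

### 2.3. Stars and pinching

For a rational $\rho$, let $\Gamma(\rho)$ be the union of the $\rho_k$-stars of all components of the $k$-th cycle, over all $k$ with $|\rho_k|=1$. This is a finite graph in the dynamical plane of the center. A *closed curve* in a graph will mean a simple one.

**Lemma 2.4.** *The graph $\Gamma(\rho)$ contains a closed curve if and only if $\rho$ lies in the face of a connection.*

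**Proof.** The stars of a connection contain a closed curve. For the converse, discard the stars with $\rho_k=1$: each is a single ray with a free end. Let $\Gamma'$ be a component of the remaining graph that contains a closed curve.

The center acts on the graph by an automorphism preserving the cyclic order at each vertex. Its first return to $\Gamma'$ therefore extends, face by face, to an orientation-preserving homeomorphism of the sphere of finite order. Such a homeomorphism is conjugate to a rotation. A vertex with nontrivial stabilizer must be one of its two poles, and this applies to every Fatou vertex.

If $\Gamma'$ has one Fatou vertex, two of its rays land together. The rays are permuted transitively, so the landing point has nontrivial stabilizer. It is the other pole, and all the rays land there. This is a simple connection.

If $\Gamma'$ has two Fatou vertices, both are fixed by the first return. They have the same period, belong to different cycles, and have opposite rotation numbers. Their stars meet, so they have the same landing points. This is a double connection. ∎

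**Definition 2.5** (Tame index). Let $\lambda\to\rho$. If $\rho_k$ is a root of unity, let $s_k$ be its order, and put
$$\ell_k=\log(\lambda_k/\rho_k)\to0,\qquad h_k=\operatorname{Re}(-1/\ell_k)>0.$$
The index $k$ is *tame* if $|\rho_k|<1$, or if $\rho_k$ is a root of unity and $\lim h_k>0$. Otherwise it is *wild*. An integer $m\ge1$ is *adapted* to $\rho$ if it is a multiple of $5$, of every $p_k$, and of every $p_ks_k$.

We recall a classical construction (see [P]). Suppose that $\rho_k$ is a root of unity, and drop the subscript $k$. Let $c$ be the critical point of this cycle, $U$ its Fatou component, and $\kappa$ the Koenigs coordinate with $\kappa(c)=1$.

In the coordinate $v=(\log\kappa)/(s\ell)$, the map $f^{ps}$ is $v\mapsto v+1$. The grand orbit of $c$ becomes a lattice $\mathbb Z+\tau\mathbb Z$, where
$$\tau=\text{(real constant)}-\frac{2\pi i}{s^2\ell},\qquad\operatorname{Im}\tau=\frac{2\pi h}{s^2}.$$
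The inverse of $\kappa$ is defined on $\{|\kappa|<1\}$, which contains the half-line $v>0$. By pulling back, it extends to each open horizontal strip between consecutive rows of the lattice.

The central lines of the strips give $s$ disjoint arcs from the attracting point to $\partial U$, permuted with the rotation number of $\rho_k$. In the Blaschke model of $U$ they land on the unique cycle with this rotation number. So these arcs and their images form a graph $\Gamma_\lambda$ isomorphic to $\Gamma(\rho)$. By the Schwarz lemma, $f^{ps}$ moves the points of the arcs by a hyperbolic distance $O(1/h)$.

**Lemma 2.6.** *Let $m$ be adapted, let $k$ be tame with $\lambda_k\ne0$, and let $c$ be its critical point. For $t\ge m$, the hyperbolic distance from $f^t(c)$ to $f^{t+m}(c)$ in their Fatou component is bounded independently of $t$ and $n$.*

**Proof.** If $|\rho_k|<1$, apply the Schwarz lemma to $\kappa^{-1}:\mathbb D\to U$. Otherwise, $\kappa^{-1}$ is defined on the slit strip $\{|\operatorname{Im}v|<\operatorname{Im}\tau\}\setminus(-\infty,0]$. Its width is bounded below, so the points $1$ and $2$ are at bounded distance in it. They correspond to $f^{ps}(c)$ and $f^{2ps}(c)$. Further iteration does not increase distances. ∎

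We use the following special case of the Boundedness Theorem of Cui and Tan [CT, Theorem 1.7].

**Theorem 2.7** ([CT]). *Let $f$ be hyperbolic. In the quotient tori of its attracting cycles, punctured at the critical orbits, choose finitely many annuli with disjoint closures whose core curves lift to arcs. Suppose that the closure of a finite union of lifts never separates the sphere. Then the quasiconformal deformations of $f$ with Beltrami form supported on the lifts of the annuli form a relatively compact subset of $\mathrm{rat}_d$.*

**Proposition 2.8** (Pinching). *Let $\rho$ be rational.*

1. *If $\Gamma(\rho)$ contains a closed curve, then $\rho\in\partial^\infty H$.*
2. *Otherwise, a sequence $\lambda\to\rho$ whose indices are all tame does not diverge.*

**Proof.** Point 1 goes back to [Ma] and [T]; here is the argument. Keep $\lambda_k=\rho_k$ if $|\rho_k|<1$, and let the other coordinates converge radially, so that $h_k\to\infty$. The resulting maps are topologically conjugate by conjugacies that respect the graphs $\Gamma_\lambda$.

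Suppose that $f\to g\in\mathrm{Rat}_d$. The Fatou components of $f$ omit three points with distinct limits, so their hyperbolic metrics dominate a fixed multiple of the spherical metric. Each edge of $\Gamma_\lambda$ thus tends to a connected set of fixed points of $g^m$, that is, to a point. So the closed curve shrinks to a point, and one of its two sides does too. Each side contains a sector between two arcs of a star, hence contains Julia points. A fixed iterate of $f$ therefore maps it over the whole Julia set. This contradicts equicontinuity.

For point 2, replace every $\lambda_k$ with $|\rho_k|<1$ by $1/2$, and call the new maps $f_1$. Choose $h_0>0$ below all the $h_k$. Take a fixed base map with these same multipliers $1/2$, and with $\ell_k=-1/h_0$ for the other indices. In each of the latter tori, take the annulus given by the middle half of a strip. An affine stretch and shear of this annulus produces any $\tau$ with larger imaginary part. So every $f_1$ is a deformation of the base map supported on these annuli.

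The graph of the base map is a forest containing no critical value of any iterate. Its iterated preimages are also forests, and they do not separate the sphere. By Theorem 2.7, we may assume $f_1\to g_1\in\mathrm{Rat}_d$.

The coordinates that we replaced stay in a compact subset of $\mathbb D$. The holomorphic motion of Julia sets therefore gives uniformly quasiconformal maps of $\mathbb S$ that conjugate $f_1$ to $f$ on the Julia sets. After normalization they converge to a homeomorphism $\varphi$. The limit of $f$ agrees with $\varphi g_1\varphi^{-1}$ on $\varphi(J_{g_1})$ outside a finite set. It thus has degree $d$, and $\lambda$ does not diverge. ∎

## 3. Necessary conditions for divergence

Throughout this section $\lambda\to\rho$, all $\lambda_k$ are nonzero, and $m$ is adapted to $\rho$. Put
$$F=f^m,\qquad\mu_k=\lambda_k^{m/p_k},\qquad\theta_k=|1-\mu_k|.$$
If $k$ is wild, then $\mu_k$ tends either to $1$ or to an *irrational rotation*, meaning a number of modulus one that is not a root of unity.

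### 3.1. Cancellation lemma

We use Epstein's setting [E2]. Let $A$ be the set of fixed points of $F$, and $V$ the set of critical values of $f$. All critical orbits are infinite and lie in different basins. So $V$ has $N$ points and is disjoint from $A$.

Let $Q$ be the space of meromorphic quadratic differentials $q$ whose poles lie in $A$ and satisfy two conditions:

- at repelling points, the poles are at most simple;
- at the points $a$ of the $k$-th attracting cycle, they are at most double, with a common coefficient $\gamma_k(q)$ of $dz^2/(z-a)^2$.

Then $\dim Q=\#A-3+N$. The differential $\nabla q=q-f_*q$ has only simple poles, all in $A\cup V$. Write $\|\cdot\|$ for the $L^1$ norm.

Let $B$ be a small neighborhood of the attracting cycles with $F(B)\subset B$. Then
$$\int_{\mathbb S\setminus B}F_*|q|=\int_{\mathbb S\setminus F^{-1}B}|q|\le\int_{\mathbb S\setminus B}|q|,$$
with strict inequality if $q\neq0$. Hence $\nabla$ is injective. By dimension, it maps $Q$ onto the space of integrable differentials with poles in $A\cup V$. Subtracting the integral of $|F_*q|$ and shrinking $B$ also gives
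$$\int_{\mathbb S}\bigl(F_*|q|-|F_*q|\bigr)\le\|q-F_*q\|\le m\|\nabla q\|.\tag{3.1}$$

**Lemma 3.1** (Cancellation). *Let $q\in Q$ and $M\gg\|\nabla q\|$. Suppose that, at some scale, $F$ tends to a map $g$ with an indifferent fixed point and $q/M$ tends to $q_\infty\ne0$. Then $g$ has degree one and $g^*q_\infty=q_\infty$.*

**Proof.** On a suitable small disk, an inverse branch $\iota$ of $F$ converges to an inverse branch $\iota_\infty$ of $g$. There we have
$$0\le|\iota^*q|+|F_*q-\iota^*q|-|F_*q|\le F_*|q|-|F_*q|.$$
Divide by $M$ and use both inequalities of (3.1). In the limit,
$$|\iota_\infty^*q_\infty|+|q_\infty-\iota_\infty^*q_\infty|=|q_\infty|.$$
So the meromorphic function $\iota_\infty^*q_\infty/q_\infty$ takes values in $[0,1]$ and is a positive constant. Thus $g^*q_\infty=Cq_\infty$ with $C>0$. Comparing leading terms at the indifferent fixed point gives $C=1$.

If $\deg g\ge2$, some repelling periodic point is neither a zero nor a pole of $q_\infty$. This contradicts $g^*q_\infty=q_\infty$. ∎

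Define a positive continuous function on $(\mathbb D\setminus\{0\})^N$ by
$$\sigma_k(\lambda)=\max_{q\in Q\setminus\{0\}}\frac{|\gamma_k(q)|}{\|\nabla q\|}.$$
The *length* of a path $\lambda(t)$ is $\int\sum_k\sigma_k\,|\dot\lambda_k/\lambda_k|\,dt$.

**Lemma 3.2.** *If two sequences are joined by paths of bounded length and one diverges, then so does the other.*

**Proof.** We start with a residue computation that is standard in transversality theory (compare [Le]). Choose a coordinate in which $A$, $V$ and the critical points avoid $\infty$. For a quadratic differential, let $\operatorname{Res}_x$ denote the coefficient of $dz^2/(z-x)$.

Along a path, consider the meromorphic $1$-form $q(z)\,(\dot f/f')(z)\,dz$. At a critical point with value $v$, its residue is $\operatorname{Res}_v(f_*q)\,\dot v$. Now let $a\in A$ and $a_1=f(a)$, and let $\gamma$ be the coefficient of the double pole of $q$ at $a$. We have
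$$\operatorname{Res}_aq=f'(a)\operatorname{Res}_{a_1}(f_*q)+\gamma\frac{f''(a)}{f'(a)},\qquad\dot a_1=\dot f(a)+f'(a)\dot a.$$
So the residue of the $1$-form at $a$ is
$$\operatorname{Res}_{a_1}(f_*q)\,\dot a_1-\operatorname{Res}_a(q)\,\dot a+\gamma\,\frac d{dt}\log f'(a).$$
The residues add up to zero, which gives
$$\sum_{x\in A\cup V}\operatorname{Res}_x(\nabla q)\,\dot x=\sum_k\gamma_k(q)\frac{\dot\lambda_k}{\lambda_k}.$$
The differentials $\nabla q$ fill the cotangent space of the Teichmüller space of $(\mathbb S,A\cup V)$. Hence a path of bounded length moves $A\cup V$ by a bounded Teichmüller distance.

Let $f$ and $\tilde f$ be the maps at the two ends. The motion of $A\cup V$ is represented by a uniformly quasiconformal map $\varphi$. Lifting the isotopy gives a map $\psi$ of the same dilatation, with $\tilde f=\varphi f\psi^{-1}$ and $\psi=\varphi$ on $A$.

Suppose that $f\to g\in\mathrm{Rat}_d$. Every rational map of degree at least $2$ has a cycle of exact period $5$ [B]. So three points of $A$ have distinct limits. Conjugate $\tilde f$ so that $\varphi$, and hence $\psi$, fixes them. Then $\varphi$ and $\psi$ converge to homeomorphisms, and $\tilde f$ converges in $\mathrm{Rat}_d$. ∎

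### 3.2. Lemmas about tubes

Let $a\ne b$ be attracting fixed points of $F$, with multipliers $\mu_a,\mu_b$. In their cylinder, consider the points at distance greater than $r$ from all critical points of $F$, the two ends included. Let $\delta=\delta(a,b)$ be the infimum of the $r$ for which $F$ is injective on this set. Then $0<\delta<\infty$.

The number $\delta$ depends continuously on $\lambda$. Indeed, injectivity near a compact set persists under perturbation, and injectivity on an open set passes to limits by Hurwitz's theorem.

**Definition 3.3** (Tube). The pair $(a,b)$ is a *tube* if $\mu_a$ tends to $1$ or to an irrational rotation, and $\delta\ll\theta$, where $\theta=|1-\mu_a|$.

For a tube, Lemma 2.3 gives $\mu_a\mu_b=1+O(\delta^2)$. The definition is therefore symmetric in $a$ and $b$.

**Lemma 3.4** (Existence of tubes). *If $k$ is wild and $\sigma_k\theta_k^2\to\infty$, then every point of the $k$-th cycle is an end of a tube.*

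**Lemma 3.5** (Size of tubes). *Suppose that every wild cycle contains an end of a tube. Then the tubes match the wild indices in disjoint pairs, and every tube satisfies*
$$|1-\mu_a\mu_b|\asymp\delta^2.$$

The rest of this section proves these two lemmas.

**Proof of Lemma 3.4.** Put the given point $a$ at $\infty$, and write $\mu=\mu_k$ and $\theta=\theta_k$. Choose $q=q(z)dz^2\in Q$ with $\|\nabla q\|\ll|\gamma_k(q)|\theta^2$. Below, $K$ denotes a large constant.

We will find an attracting fixed point $b$ such that, once $b$ is moved to $0$,
$$F(z)=z\bigl(1/\mu+o(\theta)\bigr)\tag{3.2}$$
for every sequence $z$ at cylinder distance $\gtrsim\theta$ from the critical points of $F$.

This is enough. Such a point $z$ is not mapped to an end, and two such points with the same image are at distance $o(\theta)$. By Cauchy's estimates, $F'=1/\mu+o(1)$ on a disk of cylinder radius $\asymp\theta$ around $z$. So the two points coincide, and $\delta\ll\theta$.

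**Case A: $\mu$ tends to an irrational rotation $\mu_\infty$.** With the notation of Lemma 2.2, choose $b\in A\setminus\{a\}$ with $r(b)$ minimal.

If $r(b)>0$, then $\deg g_b\ge2$. Otherwise $g_b$ would be affine, and by Lemma 2.1 its finite fixed point would be the limit of some $b'\in A$. The limit of $F$ at $(b',r)$ would then be $u/\mu_\infty$ for every $r\gtrsim r(b)$, giving $r(b')\ll r(b)$.

Put $b=0$ and $\Psi=z^2q(z)$. Consider the number $r(b)$, if it is nonzero, and those $|x|$ with $x\in A\setminus\{0,\infty\}$ that are $\gtrsim r(b)$. Let $r_1\gg\dots\gg r_l$ represent their orders of magnitude. Put $M=\max_i|\Psi|_{0,r_i}$, and let $\Psi_i$ be the limit of $\Psi(r_iu)/M$. At least one $\Psi_i$ is nonzero.

Since $\Psi(\infty)=\gamma_k(q)$, the maximum principle on $|z|\ge Kr_1$ gives $M\gtrsim|\gamma_k(q)|\gg\|\nabla q\|$. So Lemma 3.1 applies whenever $\Psi_i\ne0$. It shows that the limit of $F$ at $(0,r_i)$ has degree one, hence is $u/\mu_\infty$, and that $\Psi_i$ is invariant under this rotation. Thus every $\Psi_i$ is constant.

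The function $\Psi$ has no pole in $Kr_{i+1}\le|z|\le r_i/K$, so its means on the two boundary circles agree. All the $\Psi_i$ are therefore the same nonzero constant. In particular the limit of $F$ at $(0,r_l)$ has degree one, which forces $r(b)=0$.

The mean on $|z|=r_l/K$ now gives $\Psi(0)\ne0$. So $q$ has a double pole at $b$, and $b$ is attracting. Finally, $F$ tends to $u/\mu_\infty$ at every scale $(0,|z|)$, and holes are limits of critical points. This proves (3.2).

**Case B: $\mu\to1$.** Let $x,x'$ be critical points or finite poles of $F$, with $r(x')\lesssim r(x)$. If $|x-x'|\lesssim r(x)$, then the limit of $F$ at $(x',r(x))$ is not the identity, so $r(x')\asymp r(x)$.

We can therefore choose scales $(x_i,r_i)=(x_i,r(x_i))$ with $|x_i-x_j|\gg r_i+r_j$ for $i\neq j$, such that the disks $D_i=D(x_i,Kr_i)$ contain all critical points and finite poles. Take $K$ so large that every critical point, pole or point of $A$ within $O(r_i)$ of $x_i$ lies in $\frac12D_i$. Let $g_i=g_{x_i}$, and let $\Omega$ be the complement of the disks.

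The function
$$\Phi(z)=q(z)\,(F(z)-z)^2$$
is holomorphic on $\Omega$, and $\Phi(\infty)=\gamma_k(q)(1/\mu-1)^2$. Put $M=\max_i|\Phi|_{x_i,r_i}$. The maximum principle gives $M\gtrsim|\gamma_k(q)|\theta^2\gg\|\nabla q\|$.

At the $i$-th scale, $\Phi/M$ has a limit $\Phi_i$, and $q/M$ tends to $\Phi_i\,du^2/(g_i(u)-u)^2$. If $\Phi_i\ne0$, Lemma 3.1 shows that $g_i(u)=u+\beta_i$ with $\beta_i\ne0$, and that $\Phi_i$ is periodic. So every $\Phi_i$ is constant. By (2.1), $\Phi/M$ converges uniformly to a single constant outside the disks $2D_i$. This constant is nonzero, because some $\Phi_i$ is. Hence all the $g_i$ are translations.

It follows that $F(z)-z$ has winding number zero along each $\partial D_i$. Its only pole in $\Omega$ is the simple one at $\infty$, so it has exactly one zero $b\in\Omega$. By the choice of $K$, we have $|b-x_i|\gg r_i$. Hence $\Phi(b)\ne0$, so $q$ has a double pole at $b$, and $b$ is attracting.

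Put $b=0$. The function $F(z)/z-1$ is holomorphic on $\Omega$. At the $i$-th scale it is asymptotic to $\beta_ir_i/x_i$, away from the holes. By (2.1), outside the disks $2D_i$ it differs from its value $1/\mu-1$ at infinity by $o(\max_i r_i/|x_i|)$. Therefore $\beta_ir_i/x_i\sim1/\mu-1$ for every $i$, and $r_i\asymp\theta|x_i|$. This proves (3.2) outside the disks $2D_i$. It also holds inside them, since holes are limits of critical points. ∎

**Proof of Lemma 3.5.** Fix a tube $(a,b)$.

**The ends.** Both multipliers lie in $\mathbb D$ and their product is $1+O(\delta^2)$. So $\log|\mu_a|$ and $\log|\mu_b|$ are $o(\theta^2)$, and both ends belong to wild cycles. The two cycles are different, since $|1-\mu_a^2|\asymp\theta$.

Let $P$ be the period of the pair $(a,b)$ under $f$. For $i\in\mathbb Z/P$, let $X_i$ be the cylinder with ends $f^i(a),f^i(b)$. For $0\le i\le m$, the map $f^i:X_0\to X_i$ is injective wherever $F$ is. By Lemma 2.3(3), each $f:X_i\to X_{i+1}$ is then injective outside boundedly many disks of radius $O(\delta)$. So outside its exceptional disks it is within $O(\delta)$ of a translation $T:X_i\to X_{i+1}$.

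The map $T^m$ is the translation by $\log\mu_b$. For each fixed $t\ge1$, the map $T^{mt}$ moves points by a distance $\asymp\theta$. Consequently:

$(*)$ A $T$-orbit comes within $o(\theta)$ of a given sequence of points of $X_i$ at most once.

**Sites.** A *site* is a class of sequences of points of one $X_i$, modulo distance $O(\delta)$. A representative $z_0$ gives it the coordinate $u=(z-z_0)/(\delta z_0)$. The map $T$ acts injectively on sites, with no periodic site.

From a site $S$ to $TS$, the map $f$ converges to a rational map with expansion
$$R_S(u)=u+\beta_S+\varepsilon_S/u+\cdots$$
at infinity. Only finitely many sites contain an exceptional disk. At every other site, $R_S$ is a translation with no finite hole. Call $S$ *critical* if $\deg R_S\ge2$. Applying Lemma 2.3(4) to each $f:X_i\to X_{i+1}$ gives
$$-\log(\mu_a\mu_b)=\frac mP\,\delta^2\Bigl(\sum_{S\text{ critical}}\varepsilon_S+o(1)\Bigr).\tag{3.3}$$

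There is at least one critical site. Indeed, by the definition of $\delta$, there are points $z\ne z'$ at distance $>\delta/2$ from the critical points of $F$, with $F(z)=F(z')$. Suppose that no site is critical. Then $F$ tends to a translation from each site $S$ of $X_0$ to $T^mS$, and neither point tends to a hole. So neither is an end, and they have the same site and the same limit in it. But $F$ is injective near that limit, a contradiction.

We will show that there is exactly one critical site $S$, and that $\deg R_S=2$. Then $\varepsilon_S\neq0$, and (3.3) gives the estimate.

**Escaping critical points.** A critical point $c$ of $f$ *escapes from $X_i$* if, for every sufficiently large fixed $t$, the point $f^t(c)$, viewed in $X_{i+t}$, lies outside the exceptional disks. Its orbit then follows a $T$-orbit up to $O(\delta)$. By $(*)$, it is eventually at distance $\gtrsim\theta$ from any given finite set of sequences. We prove three points.

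1. An escaping critical point belongs to a wild cycle.
2. A critical point escapes from at most one cylinder, among those of all tubes.
3. Each tube has at least two pairs $(c,X_i)$ with $c$ escaping from $X_i$. If it has exactly two, it has exactly one critical site, of degree $2$.

**Point 1.** Suppose that $c$ escapes and its cycle is tame. Choose a late iterate $x_0$ of $c$ that lies outside the exceptional disks of $F$ in $X_0$. Put $x_l=F^l(x_0)$, and let $U$ be the Fatou component of these points. It is simply connected and omits $F^{-1}\{a,b\}$. By Lemma 2.3(1), every exceptional disk of $F$ meets the complement of $U$.

If $x_l$ is outside the exceptional disks, then $\operatorname{dist}(x_l,x_{l+1})\ge\theta/2$. By Lemma 2.6, the hyperbolic distance between these points is bounded. Koebe's theorem, applied to a lift of $U$ to the $w$-plane, shows that $U$ contains a disk of radius $\gtrsim\theta$ around $x_{l+1}$. So $x_{l+1}$ is also outside the exceptional disks.

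The constants do not depend on $l$, so for fixed $n$ the induction continues forever. This is impossible, because $x_l$ converges to the attracting point in $U$.

**Point 2.** Suppose that $c$ escapes from two different cylinders. Since $f$ is injective on $A$, iterating gives a point $x$ and two different cylinders $X,X'$, with parameters $\delta,\theta$ and $\delta',\theta'$. In $X$, the map $F$ is a translation up to $O(\delta)$ outside boundedly many disks of radius $O(\delta)$. The same holds in $X'$ with $\delta'$, and we may take $x$ outside all these disks. Let $a'$ be an end of $X'$ that is not an end of $X$. We may also assume that $x$ and $F(x)$ are at distance $\gtrsim\theta$ from $a'$ in $X$.

In $X$, take a round circle $C$ about $a'$, of radius $r$ with $\delta\ll r\ll\theta$, that avoids the disks of $X$. Then $F(C)$ is also at distance $\gtrsim\theta$ from $a'$.

Now use a Möbius coordinate in which $a'=\infty$, the other end of $X'$ is $0$, and $C$ has radius $1$. Since $r\ll\theta$, the points $x$ and $F(x)$ and the curve $F(C)$ are all within $o(1)$ of the center of $C$.

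Outside the disks of $X'$ we have $F(y)=\mu'y(1+O(\delta'))$, with $|\mu'|\to1$ and $|1-\mu'|\asymp\theta'$. Hence $\theta'|x|\asymp|F(x)-x|\to0$, and so $\delta'|y|\to0$ on $C\cup\{x\}$. The disks of $X'$ thus cover only a vanishing part of $C$. For $y\in C$ outside them,
$$F(y)-F(x)=\mu'(y-x)+o(1).$$
The left side tends to $0$, while the modulus of the right side tends to $1$. This is a contradiction.

**Point 3.** Call a critical point $y$ of some $R_S$ *free* if its orbit under $R_S,R_{TS},R_{T^2S},\dots$ never reaches $\infty$. This orbit, including $y$, contains finitely many holes. Lemma 2.1 gives two possibilities.

- If it contains no hole, then $y$ is the limit of $\deg_yR_S-1$ escaping critical points of $f$.
- Otherwise, its last hole is the limit of at least two escaping critical points of $f$.

Suppose that $R_S$ has degree $e\ge2$. Since $\infty$ is a simple pole, at most $e-2$ critical points lie over $\infty$. So at least $e$ critical points, with multiplicity, have finite values. A single fiber contains at most $e-1$ of them. Thus $R_S$ has at least two distinct finite critical values.

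Let $S$ be the last critical site in its $T$-orbit. All its critical points with finite values are free, and those with different values have disjoint orbits. If these orbits contain no hole, they give at least $e$ escaping pairs. If one of them contains a hole, they give at least three. This proves the lower bound.

Now suppose that the tube has exactly two escaping pairs. Then $e=2$, and the two pairs correspond to the two critical points of $R_S$, which are not holes. No other $T$-orbit contains a critical site.

Suppose that there is an earlier critical site in the orbit of $S$, and let $S'$ be the latest one. Two distinct finite critical values of $R_{S'}$ arrive at two distinct finite points of $S$. One of these is not the unique finite pole of $R_S$, so $R_{S'}$ has a free critical point. It gives an escaping pair located at $S'$ or at a hole, which is a third pair. Hence $S$ is the only critical site.

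**Conclusion.** Choose one tube in each $f$-orbit of unordered pairs that contains a tube, starting with $(a,b)$. Let $\nu$ be the number of chosen tubes. By hypothesis there are at most $2\nu$ wild indices. By Points 1 and 2, the total number of escaping pairs is at most the number of wild indices. By Point 3 it is at least $2\nu$.

So equality holds throughout. The chosen tubes join disjoint pairs of cycles, and each has exactly two escaping pairs. Point 3 and (3.3) finish the proof. ∎

## 4. Components of disjoint type

We now prove the classification, and then deduce Theorem 2.

**Theorem 1.** *The set $\partial^\infty H$ is the closure of the union of the faces of the connections.*

The rational points of a face lie in $\partial^\infty H$, by Lemma 2.4 and Proposition 2.8(1). They are dense in the face and $\partial^\infty H$ is closed. This gives one inclusion.

For the other, let $\mathcal N$ be an open subset of $\overline{\mathbb D}^N$ that meets $\partial^\infty H$. We must show that it meets a face.

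**Choice of a sequence.** There are diverging sequences with limit in $\mathcal N$. After a small perturbation, all their coordinates are nonzero. Among these sequences, choose $\lambda\to\rho$ with the largest number of tame indices. We claim that all its indices are tame. Suppose not, and fix $m$ adapted to $\rho$.

**Pushing the wild multipliers inward.** For each wild $k$, define a height $y_k$ and a direction $e_k$ as follows.

- If $\rho_k$ is a root of unity, put $y_k=h_k$ and $e_k=\ell_k^2/|\ell_k|^2$.
- Otherwise, put $y_k=-\log|\lambda_k|$ and $e_k=-1$.

In both cases $y_k\to0$. Keep the tame coordinates fixed, and move the wild ones according to
$$\dot\lambda_k/\lambda_k=e_k/\sigma_k(\lambda).$$
The right side is continuous, so solutions exist. In the first case, $\operatorname{Im}(1/\ell_k)$ is constant, $|\ell_k|$ decreases, and $\dot y_k=1/(\sigma_k|\ell_k|^2)$. In the second case, $\dot y_k=1/\sigma_k$.

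Fix a small $\varepsilon>0$. Stop at time $1$, or earlier if some $y_k$ reaches $\varepsilon$. For each $n$ the solution stays in a compact subset of $(\mathbb D\setminus\{0\})^N$ until then, and
$$\dot y_k\asymp\frac1{\sigma_k\theta_k^2}.$$

The path has length at most $N$, so the sequence of endpoints diverges by Lemma 3.2. If $\varepsilon$ is small, its limit lies in $\mathcal N$. If some $y_k$ had a nonzero limit at the endpoint, the index $k$ would have become tame, contradicting our choice. So the solution runs until time $1$, and $y_k(1)\to0$ for every wild $k$. Hence
$$\int_0^1\sum_{k\text{ wild}}\frac{dt}{\sigma_k\theta_k^2}\longrightarrow0.$$

Replace $\lambda$ by a point of the path at which the integrand is minimal. The new sequence diverges and has the same limit and the same tame indices. It satisfies $\sigma_k\theta_k^2\to\infty$ for every wild $k$. By Lemmas 3.4 and 3.5, tubes match the wild indices in disjoint pairs. Choose one tube for each pair.

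**Turning a tube.** Take one pair $\{j,k\}$, with tube $(a,b)$ and $a$ in the $j$-th cycle. For $0\le t\le1$, put
$$\lambda_j(t)=\lambda_je^{\pm ip_jt},\qquad\lambda_k(t)=\lambda_ke^{\mp ip_kt},$$
and keep the other coordinates fixed. For every chosen tube, the product of the two multipliers of $F$ is independent of $t$. Choose the sign so that $\theta_j(t)\gtrsim\theta_j(0)$ for small $t$. If $\mu_j\to1$, this is the sign of $\arg\mu_j$; otherwise either sign works.

Follow the ends of the chosen tubes along the path, and let $\eta(t)$ be the maximum of $\delta/\theta$ over them. It is positive and continuous in $t$, and $\eta(0)\to0$. Let $t^*$ be the first time at which $\eta(t)=\sqrt{\eta(0)}$, or $t^*=1$ if there is none.

We claim that $\lim t^*>0$. Otherwise $\lambda(t^*)\to\rho$, the tame coordinates are unchanged, and the chosen pairs are still tubes at time $t^*$. Lemma 3.5 then applies at both times $0$ and $t^*$. Since the products of multipliers are constant, it gives $\delta(t^*)\asymp\delta(0)$ for each chosen tube. Hence $\sqrt{\eta(0)}=\eta(t^*)\lesssim\eta(0)$, which is impossible.

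So the argument of $\lambda_j(t)$ sweeps an interval of definite length before time $t^*$. Choose a root of unity $\zeta$ whose argument is inside the limiting interval, close to $\rho_j$ and with $\zeta^{m/p_j}\ne1$. Stop at the time $t<t^*$ at which $\lambda_j(t)$ lies on the radius ending at $\zeta$.

The limit of $\lambda(t)$ lies in $\mathcal N$. The indices that were tame remain tame. The index $j$ is now tame too, since $\lambda_j(t)\to\zeta$ radially.

This new sequence still diverges. Suppose that $f\to g\in\mathrm{Rat}_d$. The point $a$ tends to a fixed point of $g^m$ with multiplier $\zeta^{m/p_j}\ne1$, so $b$ has a different limit. We also have $\delta(a,b)\le2\sqrt{\eta(0)}\to0$. Therefore $g^m$ is injective outside a finite set, which is impossible.

We have found a diverging sequence with limit in $\mathcal N$ and more tame indices. This contradiction proves the claim.

**End of the proof of Theorem 1.** All indices of $\lambda$ are tame, so $\rho$ is rational. Since $\lambda$ diverges, Proposition 2.8(2) shows that $\Gamma(\rho)$ contains a closed curve. By Lemma 2.4, the point $\rho\in\mathcal N$ lies in the face of a connection. ∎

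**Proof of Theorem 2.** The component is bounded exactly when $\partial^\infty H$ is empty, so the criterion follows from Theorem 1.

In a Jordan domain, distinct internal rays land at distinct points. So there is no simple connection. A double connection would give two components of equal period, in different cycles, with at least two common periodic boundary points. Each of the two hypotheses excludes this. ∎

## 5. The case of degree 2

### 5.1. Examples

Both kinds of connection occur in degree $2$, where Theorem 1 can be checked against the formulas of [M1].

**The center $z^2-1$.** Let $\lambda_1$ be the multiplier of the attracting fixed point and $\lambda_2$ that of the $2$-cycle. The external rays of angles $1/3$ and $2/3$ land together, so $(1,-1)$ is a simple connection. There is no other connection. Theorem 1 gives $\partial^\infty H=\{-1\}\times\overline{\mathbb D}$.

The first two elementary symmetric functions $\Sigma_1,\Sigma_2$ of the fixed point multipliers are coordinates on $\mathrm{rat}_2$. Here they equal
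$$\Sigma_1=\frac{\lambda_1^3+\lambda_1\lambda_2+2}{(1+\lambda_1)^2},\qquad\Sigma_2=\lambda_2-2\Sigma_1.$$
They are unbounded exactly near the face $\lambda_1=-1$.

**The center $z^2$.** The connections are the double connections $(1,2,\zeta)$, for all roots of unity $\zeta\ne1$. So $\partial^\infty H=\{(\zeta,\bar\zeta):|\zeta|=1\}$, as computed in [DL]. Here
$$f_\lambda(z)=z\,\frac{z+\lambda_1}{\lambda_2z+1},$$
and the third fixed point has multiplier $(2-\lambda_1-\lambda_2)/(1-\lambda_1\lambda_2)$.

The point $(1,1)$ belongs to $\partial^\infty H$, although the radial path to it converges. So the closure in Theorem 1 is needed even at rational points. Sequences diverging toward $(1,1)$ are the simplest case in which Section 4 must turn a tube whose multipliers tend to $1$.

### 5.2. Comparison with Epstein's approach

In the last example the critical points are $(-1\pm\sqrt{1-\lambda_1\lambda_2})/\lambda_2$. When $\lambda_1\lambda_2\to1$, their distance in the cylinder is comparable to $|1-\lambda_1\lambda_2|^{1/2}$. This relation underlies the rescaling in [E1]. Lemma 3.5 recovers it in every degree, because the count of critical points leaves each tube a single quadratic site.

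The proofs in [E1] and [NP], like the classifications in [K] and [A], use a precise description of the rescaling limits of maps with two critical points. We examine only the scales nearest to each attracting cycle. Lemma 3.1 applies to a limit of degree at least $2$ as soon as it has an indifferent fixed point, whatever the rest of its dynamics.

**Conclusion.** For disjoint type, every point of the obstructed boundary is a limit of points reached by pinching a connection. The hypothesis of disjoint type is used throughout: it makes the multipliers coordinates on $H$, and it gives the equality in the count of Lemma 3.5. Our argument does not treat components in which a cycle attracts several critical points. It also does not give the bounds on postcritical sets obtained in [DL].

## References

[A] M. Arfeux, *Approximability of dynamical systems between trees of spheres*, arXiv:1408.2118.

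[B] I. N. Baker, *Fixpoints of polynomials and rational functions*, J. London Math. Soc. 39 (1964).

[CT] G. Cui and L. Tan, *Hyperbolic-parabolic deformations of rational maps*, Sci. China Math. 61 (2018). Numbering as in arXiv:1501.01385.

[DL] D. Dudko and Y. Luo, *Sierpinski carpet hyperbolic components of disjoint type are bounded*, arXiv:2509.25658.

[E1] A. Epstein, *Bounded hyperbolic components of quadratic rational maps*, Ergodic Theory Dynam. Systems 20 (2000).

[E2] A. Epstein, *Infinitesimal Thurston rigidity and the Fatou–Shishikura inequality*, arXiv:math/9902158.

[FG] C. Favre and C. Gong, *Generalized rescaling limits of a sequence of rational maps*, arXiv:2605.10131.

[G] L. Goldberg, *Fixed points of polynomial maps I: Rotation subsets of the circles*, Ann. Sci. École Norm. Sup. 25 (1992).

[K] J. Kiwi, *Rescaling limits of complex rational maps*, Duke Math. J. 164 (2015).

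[Le] G. Levin, *Multipliers of periodic orbits in spaces of rational maps*, Ergodic Theory Dynam. Systems 31 (2011).

[Lu] Y. Luo, *Trees, length spectra for rational maps via barycentric extensions, and Berkovich spaces*, Duke Math. J. 171 (2022).

[Ma] P. Makienko, *Unbounded components in parameter space of rational maps*, Conform. Geom. Dyn. 4 (2000).

[Mc] C. McMullen, *The classification of conformal dynamical systems*, Current Developments in Mathematics, 1995.

[M1] J. Milnor, *Geometry and dynamics of quadratic rational maps*, Experiment. Math. 2 (1993).

[M2] J. Milnor, *Hyperbolic components*, with an appendix by A. Poirier, arXiv:1205.2668.

[NP] H. Nie and K. Pilgrim, *Bounded hyperbolic components of bicritical rational maps*, arXiv:1903.08873.

[P] C. L. Petersen, *No elliptic limits for quadratic maps*, Ergodic Theory Dynam. Systems 19 (1999).

[T] L. Tan, *On pinching deformations of rational maps*, Ann. Sci. École Norm. Sup. 35 (2002).
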